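\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bits}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{Real-Time Tree Codes and the\\ Logarithmic Cost of Online Encoding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spielman showed that asymptotically good block codes can be encoded and decoded with constant work per symbol. For tree codes, their online counterparts, explicit constructions were found only this year, by Dittmer and Ostrovsky and by Wang. We determine how much work it takes to encode a tree code online, and we give a tree code that can be decoded as fast as its symbols arrive.

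For every rate below $1$ we construct an explicit infinite tree code with constant alphabet and constant distance whose encoder and decoder take \emph{constant worst-case time per symbol} on a word RAM. Both are deterministic and need no preprocessing, and the decoder tolerates a constant fraction of adversarial errors. The first $n$ symbols are computed by an online circuit of size $O(n\log n)$. This is optimal: \emph{every} tree code of constant distance, over any alphabet, needs online circuits of size $\Omega(n\log n)$. We prove a corresponding tight bound in the cell-probe model, and show that no asymptotically good tree code is defined by constraints on $o(\log n)$ symbols. Thus good LDPC codes and good constant-query strongly locally testable codes have no tree code analogues.
\end{abstract}

\section{Introduction}

A family of block codes is asymptotically good if its rate and relative distance stay bounded away from zero. Such codes were first shown to exist, then constructed explicitly, and finally made optimally efficient. In the last step, Sipser and Spielman~\cite{SS96} gave good codes that have constant-weight parity checks and are decodable in linear time, and Spielman~\cite{Spi96} gave good codes that are both encodable and decodable in linear time.

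A block code needs the whole message in advance, which is not available in a conversation or a control loop. For these settings Schulman~\cite{Sch96} introduced tree codes. Call a map $T$ from sequences to sequences \emph{online} if $T(x)_t$ depends only on $x_1,\dots,x_t$.

\begin{definition}[Tree codes~\cite{Sch96}]
An online map $T$ with input alphabet $\bits^k$ and output alphabet $\Sigma$ is a \emph{tree code with distance $\delta>0$} if the following holds. Whenever $x$ and $x'$ first differ at time $s$, and $t\ge s$, the words $T(x)$ and $T(x')$ differ in at least $\delta(t-s+1)$ positions of $[s,t]$. The \emph{rate} is $k/\log_2|\Sigma|$. The \emph{depth} is the length of the sequences, and may be infinite.
\end{definition}

Schulman proved that asymptotically good tree codes exist. Explicit constructions reached rate $\Omega(1/\log n)$ at depth $n$~\cite{EKS94}, and much later $\Omega(1/\log\log n)$~\cite{CHS18,BCY22}. Cohen, Schulman and Srivastava~\cite{CSS26} explained these rates. The constructions tile the message with block codes at many scales, this creates a property that they call \emph{immediacy}, and immediacy costs rate at every scale. Behind their barrier lay a broader question: how close are tree codes to block codes?

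Dittmer and Ostrovsky~\cite{DO26} and Wang~\cite{Wan26} have since constructed explicit asymptotically good tree codes. The encoder of~\cite{DO26} works on words of $\Theta(\log^2 n)$ bits, and uses $O(1)$ amortized and $O(\log^2 n)$ worst-case operations per symbol. Wang encodes and decodes a whole prefix of length $n$ in $\widetilde O(n)$ bit operations. This leaves the last of the three steps: what is the true computational cost of a tree code?

\subsection{The cost of a tree code}

A receiver needs an up-to-date estimate of the message after every symbol. It cannot always be right, because the latest symbols may all be corrupted. The standard requirement is that it be right whenever every suffix of the received word has a small fraction of errors. Our first result meets this requirement with constant work per step.

\begin{theorem}[Construction; informal]\label{thm:inf-upper}
For every $\rho<1$ there is an explicit infinite linear tree code with constant alphabet, constant distance and rate at least $\rho$ that is encoded and decoded online, deterministically, in $O(1)$ worst-case time per symbol on a RAM with logarithmic word size. Its first $n$ symbols are computed by an online circuit of size $O(n\log n)$.
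\end{theorem}

Spielman's encoder uses $O(1)$ bit operations per symbol. Ours uses $O(\log n)$, packed into $O(1)$ word operations. Our second result shows that this difference is inherent.

\begin{theorem}[Lower bounds; informal]\label{thm:inf-lower}
Let $T$ be any tree code, linear or not, of depth $n$ and constant distance.
\begin{enumerate}
\item Every online circuit for $T$ has $\Omega(n\log n)$ wires.
\item If input symbols and memory cells have $\Theta(\log n)$ bits, every online encoder for $T$ makes $\Omega(\log n)$ amortized cell probes per symbol. For binary input, constant time per symbol requires cells of $\Omega(\log n)$ bits.
\item If the alphabet is constant and each prefix of $T$ is defined by constraints on at most $q$ symbols, then $q=\Omega(\log n)$.
\end{enumerate}
\end{theorem}

The first two items are tight. For word-size symbols, run one copy of the binary code of Theorem~\ref{thm:inf-upper} for each bit of the symbol. Together the theorems give a quantitative answer to the question of~\cite{CSS26}. The logarithmically many scales of a tree code need not cost any rate, but each must be paid for in computation.

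\paragraph*{Limitations} The circuit lower bound concerns online circuits, in which no path leads from an input to an earlier output. We prove no lower bound for unrestricted circuits or for decoders, and no upper bound matching the third item. Our distance and decoding radius are small constants, and the constants in the running times are very large.

\subsection{Related work}

\paragraph*{Constructions} Our code starts from the dyadic tiling of~\cite{EKS94}. We avoid immediacy by adding the scales together, each shifted by its own amount. This idea is due to Dittmer and Ostrovsky~\cite{DO26} and Wang~\cite{Wan26}, who apply it to Cauchy matrices, and has a precursor in work of Yankovitz~\cite{Yan25}. We apply it to arbitrary linear block codes. From Wang we also take the idea of ordering recovery tasks so that interference can be cancelled, and the use of two rounds of alphabet reduction. Spreading block computations over time follows~\cite{FS74,DO26}, and overlapping finite codes to get an infinite one follows~\cite{BCY22}. The main new steps are the two decoders of Sections~\ref{sec:realtime} and~\ref{sec:window}.

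\paragraph*{Online decoding} The classical method is sequential decoding, and our decoder backtracks using the metric of Fano~\cite{Fan63}. Sequential decoders have heavy-tailed running times even under random noise~\cite{JB67}. Efficient online decoding is also a concern in control over noisy channels~\cite{SM06,SH11}. For deterministic interactive coding, Brakerski, Kalai and Saxena~\cite{BKS20} showed how to obtain polynomial time from any explicit tree code.

\paragraph*{Lower bounds} We use the overlap, or information transfer, method~\cite{PFM74,PD06,CJS13}. To our knowledge it has not been applied to tree codes. It cannot by itself handle unrestricted circuits. It gives an $\Omega(n\log n)$ online bound for the subset-sum transform, which has unrestricted circuits of size $O(n(\log n)^{1/2+\eps})$~\cite[Theorem~5.9]{Tom26}. Locally testable tree codes were introduced by Mour, Rosen and Rothblum~\cite{MRR24}. Our third bound contrasts with the good constant-query locally testable block codes of~\cite{DELLM22,PK22}.

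\subsection{Technical overview and organization of the paper}

Our central notion, introduced in Section~\ref{sec:defs}, is \emph{window decoding}. Given the message up to time $a$, and the next $L$ received symbols with a small fraction of errors, one must extend the message by $\Omega(L)$ symbols in time $O(L)$. We show that this implies real-time decoding. A decoder that is $d$ symbols behind decodes a window of length $d$ and tests the result. If the test fails, it discards $d$ more symbols.

Section~\ref{sec:construction} builds a window-decodable code. The difficulty is that cancelling interference between scales works only towards a target time at which \emph{every} suffix has few errors. Most times in a window qualify, but an adversary can cheaply spoil any fixed choice, and we cannot afford to try more than a constant number. We therefore let the target move. The decoder marks the times at which its estimate disagrees with the received word. When marks become dense near the target, it moves the target back and keeps its work. A covering argument bounds the total retreat.

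Section~\ref{sec:lower} proves the lower bounds. Once the past is fixed, every tree code has the neighborhood decoding property that underlies immediacy in~\cite{CSS26}. This conditional form does not bound the rate. It does force $\Omega(n)$ bits to move inside the encoder at each scale, and no wire serves two scales. Section~\ref{sec:apps} gives two applications.

\section{Preliminaries}

\paragraph*{Notation} Intervals are sets of integers, $x_I$ is the restriction of $x$ to $I$, and $\lg=\log_2$. Linear means $\F_2$-linear. Algorithms are deterministic and run on a word RAM with the usual arithmetic, Boolean and shift instructions. For a run of $n$ steps, words have at least $c\lg(n+2)$ bits, for a suitable constant $c$. Programs do not depend on $n$ and have no preprocessing phase. Except in the lower bounds, constants may depend on $k$.

\subsection{Sparse sets}

A set $E$ of positive integers is \emph{$\delta$-sparse at $t$} if $|E\cap(s,t]|\le\delta(t-s)$ for all $s<t$. Every set is $\delta$-sparse at $0$. We use the discrete rising sun lemma.

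\begin{lemma}\label{lem:sun}
Let $t'$ be the last time in $[0,t]$ at which $E$ is $\delta$-sparse. Then $|E\cap(t',t]|\ge\delta(t-t')$. Consequently a finite set $E$ fails to be $\delta$-sparse at no more than $|E|/\delta$ times.
\end{lemma}
\begin{proof}
Put $f(s)=\delta s-|E\cap[1,s]|$. Then $E$ is $\delta$-sparse at $s$ exactly when $f(s)$ is the maximum of $f$ on $[0,s]$. So $t'$ maximizes $f$ on $[0,t]$, and $f(t)\le f(t')$. For the second claim, apply the first to each maximal run of times at which $E$ is not sparse.
\end{proof}

\subsection{Block codes}

We use two published results. Both hold for all large $m$, by shortening.
\begin{itemize}
\item \cite{SS96}: For every $\eta'>0$ there are binary matrices $M$ with $m$ columns, at most $\eta' m$ rows and $O(m)$ ones, such that any vector $e$ of weight at most $\alpha m$ can be found from $Me$ in time $O(m)$. Here $\alpha=\alpha(\eta')>0$.
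\item \cite{Spi96}: There are binary linear codes of dimension $m$ and length $O(m)$ that are encoded by XOR circuits of size $O(m)$ and decoded from a constant fraction of errors in time $O(m)$.
\end{itemize}
Both require the underlying expander graphs to be written down first. This takes time $O(m^{c_0})$ for an absolute integer constant $c_0$. A tensor product removes this cost.

\begin{lemma}\label{lem:block}
For every $k$ there are $\eps\in(0,1)$ and linear maps $P_N\colon(\bits^{k+7})^N\to\bits^N$, for all $N\ge1$, with the following properties. An XOR circuit of size $O(N)$ for $P_N$ can be built in time $O(N)$. Given $u$ with at most $\eps N$ wrong symbols and $P_N(u)$ with at most $\eps N$ wrong bits, one can find $u$ in time $O(N)$.
\end{lemma}
\begin{proof}
Fix $\eta>0$. Append to $v\in\bits^m$ the Spielman encoding of $Mv$, where $Mv$ is padded to $\lfloor\eta' m\rfloor$ bits. For small $\eta'$ this adds at most $\eta m$ check bits. To decode, recover $Mv$, and then find the error in $v$ from its syndrome. This corrects a constant fraction $\eps_0$ of errors in linear time. For bounded $m$, use no check bits and take $\eps_0<1/m$.

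Now take the $c_0$-fold tensor power of this systematic code, with $m=\lceil((k+7)N)^{1/c_0}\rceil$. It is built and encoded in time $O(N)$. It has at most $((1+\eta)^{c_0}-1)m^{c_0}\le N$ check bits if $\eta$ is small. Let $P_N$ output them, padding the input and output with zeros.

Decode all lines along one axis. If the error fraction is $\zeta$, at most a $\zeta/\eps_0$ fraction of these lines is decoded wrongly. Each resulting slice is then a word of the next lower tensor power, with errors only at those lines. By induction an $\eps_0^{c_0}$ fraction of errors is corrected in time $O(N)$. Take $\eps=\eps_0^{c_0}/2$.
\end{proof}

We also apply $P_N$ to $k$-bit symbols, by padding. The decoder is clocked, so it stops in time $O(N)$ on every input. Decoding the all-zero word shows that
\begin{equation}\label{eq:dist}
\text{if $u$ and $P_N(u)$ each have at most $\eps N$ nonzero symbols, then $u=0$.}
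\end{equation}

\section{Window-decodable codes}\label{sec:defs}

We first fix the computational notions. In step $t$ an encoder receives $x_t$ and outputs $T(x)_t$. It is \emph{real-time} if it executes $O(1)$ instructions in every step.

\begin{definition}[Real-time decoders]
A \emph{real-time decoder of radius $\delta$} for $T$ receives a symbol $y_t$ in step $t$ and maintains a stack of input symbols. It executes $O(1)$ instructions, including pushes and pops, in every step. For all $x$, $y$ and $t$, if the error set $\{i:y_i\ne T(x)_i\}$ is $\delta$-sparse at $t$, then the stack at the end of step $t$ is $x_{[1,t]}$.
\end{definition}

\begin{definition}[Window decoding]
Let $T$ be a linear online map and $\gamma,\theta\in(0,1)$. A \emph{$(\gamma,\theta)$-window decoder} takes $a\ge0$, $L\ge1$ and a word $y$ on $(a,a+L]$, and outputs $\lceil\theta L\rceil$ symbols in time $O(L)$. These equal $x_{(a,a+\lceil\theta L\rceil]}$ whenever $x$ vanishes on $[1,a]$ and $y$ differs from $T(x)$ in at most $\gamma L$ positions. The decoder may read message-independent tables that the encoder builds during its first $a$ steps.
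\end{definition}

\begin{definition}[Models for the lower bounds]\mbox{}
\begin{itemize}
\item In an \emph{online circuit} every gate has a time, and no wire leads to an earlier time. The bits of $x_t$ are inputs of time $t$, and $T(x)_t$ is a function of the gates of time $t$. Gates may compute arbitrary Boolean functions of any fan-in. The size is the number of wires.
\item A \emph{cell-probe encoder} has a memory of $w$-bit cells with arbitrary fixed initial contents. In step $t$ it is given $t$ and $x_t$, deterministically and adaptively reads and writes cells, and outputs $T(x)_t$. Only the memory is kept between steps.
\item A tree code is \emph{$q$-local} if, for every $t$ up to its depth, every $y\in\Sigma^t$ that is not a prefix of a codeword has a \emph{witness}: a set of at most $q$ positions on which $y$ agrees with no codeword.
\end{itemize}
\end{definition}

Any circuit with no path from an input to an earlier output can be made online. Give each gate the time of the latest input that reaches it, and add a copy gate for each output bit. A tree code is $q$-local if each prefix code is defined by parity checks on at most $q$ symbols. It is also $q$-local if each prefix code has a $q$-query tester that always accepts codewords and rejects every other word with positive probability.

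\subsection{Main results}

\begin{theorem}[Real-time tree codes]\label{thm:upper}
For every $k\ge1$ there are $\delta>0$ and a systematic linear infinite tree code with input alphabet $\bits^k$, output alphabet $\bits^{k+86}$ and distance $\delta$ that has a real-time encoder and a real-time decoder of radius $\delta$. For $n\ge2$, its first $n$ symbols are computed by an online XOR circuit of size $O(n\log n)$.
\end{theorem}

\begin{theorem}[Lower bounds]\label{thm:lower}
Let $T$ be a tree code of depth $n$ and distance $\delta$, with alphabets $\bits^k$ and $\Sigma$. Put $K=2\lceil1/\delta\rceil$ and $H=\lfloor\log_K n\rfloor$, and assume $H\ge1$.
\begin{enumerate}
\item Every online circuit for $T$ has size at least $kHn/4$.
\item On a uniformly random message, every cell-probe encoder for $T$ makes in expectation at least
$n\,(kH/4-1)/(w+4+2\lg(KH))$ probes.
\item If $T$ is $q$-local, then $q\,|\Sigma|\,(\lceil\lg|\Sigma|\rceil+6)\ge kH/8-1$.
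\end{enumerate}
\end{theorem}

\subsection{Window decoding and real-time decoding}\label{sec:realtime}

\begin{proposition}\label{prop:realtime}
Let $\gamma,\theta$ be rational. A linear online map $T$ with a real-time encoder and a $(\gamma,\theta)$-window decoder is a tree code with distance $\gamma$. It has a real-time decoder of radius $\delta=\gamma\theta/5$.
\end{proposition}
\begin{proof}
Let $x$ first be nonzero at time $a+1$. If $T(x)$ had at most $\gamma L$ nonzero symbols in $(a,a+L]$, the all-zero word would decode both to $x$ and to $0$. This proves the distance.

\emph{The decoder.} We run the encoder on the contents $z$ of the stack. By logging overwritten cells, we support both push and pop in constant time. Let $p$ be the length of $z$, and let $Z=\{i\le p:T(z)_i\ne y_i\}$.

The decoder works in \emph{rounds}, which may span many steps. Between rounds, in step $\tau$, it is \emph{idle} if $p=\tau$. Otherwise it starts a round with \emph{backlog} $d=\tau-p$:
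\begin{enumerate}
\item Compute the encoding of $z$ followed by $d$ zeros, and subtract it from $y$ on $(p,\tau]$. Apply the window decoder to the difference and push its output onto $z$. The new length is $p'=p+\lceil\theta d\rceil\le\tau$.
\item \emph{Accept} if now $|Z\cap(s,p']|\le\frac\gamma2(p'-s)$ for all $0\le s\le p$. Otherwise \emph{reject}, and pop the stack down to length $\max(0,p-d)$.
\end{enumerate}
For the test we store with the stack the numbers $\frac\gamma2 s-|Z\cap[1,s]|$ and their running maxima. A round then costs at most $C_0d$ instructions, for a constant $C_0$. In each step the decoder executes $C=\lceil20C_0/\theta\rceil$ instructions, unless it becomes idle.

\emph{Reliable rounds.} Fix a time $t$ at which the error set $E$ is $\delta$-sparse, and consider rounds that start in steps $\tau\le t$. At the start of a round, let $a\le p$ be the length of the longest common prefix of $z$ and $x$. Call the round \emph{reliable} if $\tau-a\ge t-\tau$. In a reliable round, every $s\le a$ satisfies $t-s\le2(\tau-s)$ and $p'-s\ge\theta(\tau-s)$. Hence
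\begin{equation}\label{eq:reliable}
|E\cap(s,\tau]|\le\delta(t-s)\le\tfrac{2\gamma}5(p'-s).
\end{equation}
If $a=p$, then by \eqref{eq:reliable} the window has at most $\gamma d$ errors, so the pushed symbols are correct. Then $Z=E\cap[1,p']$, and the round accepts by \eqref{eq:reliable}. If $a<p$, then $T(z)$ and $T(x)$ differ in at least $\gamma(p'-a)$ positions of $(a,p']$. By \eqref{eq:reliable} at least $\frac{3\gamma}5(p'-a)$ of them lie in $Z$, and the round rejects.

Put $F=t-a$. No round decreases $a$ by more than $\tau-a$, because $p-d\ge a-(\tau-a)$. Consider a sequence of consecutive reliable rounds that starts with $F=F_0$. While the stack contains a wrong symbol, the rounds reject. Their backlogs are at most $F_0$ and at least double each time, so they sum to at most $2F_0$. After these rounds the stack is a prefix of $x$, and $F\le2F_0$. Each further round accepts, has backlog between $F/2$ and $F$, and multiplies $F$ by at most $1-\theta/2$. So the whole sequence costs at most
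\begin{equation}\label{eq:run}
C_0(2F_0+4F_0/\theta)\le6C_0F_0/\theta.
\end{equation}

\emph{Meeting the deadline.} Let $\sigma\le t$ be the last step in which an unreliable round starts or the decoder becomes idle. We regard the decoder as idle in step $0$. Suppose that $u=t-\sigma>0$.

If an unreliable round starts in step $\sigma$, take the last such round. It has $d\le\sigma-a<u$, so it costs at most $C_0u$ and leaves $F\le u+2(\sigma-a)<3u$. Otherwise the decoder becomes idle in step $\sigma$. Then either $\sigma=0$, or its last round started in step $\sigma$, was reliable, and accepted. In either case $F=u$.

All later rounds that start by step $t$ are reliable. By \eqref{eq:run}, the work on rounds starting by step $t$ that remains after step $\sigma$ is at most $C_0u+18C_0u/\theta<Cu$. So the decoder becomes idle in one of the steps $\sigma+1,\dots,t$, contradicting the choice of $\sigma$.

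Thus $\sigma=t$. All rounds starting in step $t$ are reliable, so the decoder becomes idle in step $t$ after a reliable accepting round. Its stack is then $x_{[1,t]}$.
\end{proof}

\section{Construction of window-decodable codes}\label{sec:construction}

\subsection{The layered code}

Fix $J\ge1$ and let $W=\bits^J$. Elements of $W$ will fit in a machine word. Applying $P_N$ separately in each of the $J$ bit positions gives a map $(W^k)^N\to W^N$, which we also call $P_N$. It is encoded in time $O(N)$, by running the XOR circuit on words. It is decoded in time $O(JN)$, one bit position at a time.

At each time $i\ge1$ the message consists of \emph{entries} $x[\ell,i]\in W^k$, one for each \emph{layer} $\ell\in[1,J]$. For a \emph{scale} $j\in[0,J)$, a \emph{$j$-block} is an interval $I=(b2^j,(b+1)2^j]$ with $b\ge0$. Its \emph{slot} is $I^+=I+2^{j+1}$. Define
\[
c[\ell,j,I^+]=P_{2^j}(x[\ell,I]),\qquad c[\ell,j,\tau]=0\ \text{ for }\tau\le2^{j+1},
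\]
and add these words into fewer than $7J$ \emph{rows} of \emph{checks}:
\begin{equation}\label{eq:rows}
Y[r,\tau]=\sum_{(\ell,j):\ 6\ell-j=r}c[\ell,j,\tau],\qquad 7-J\le r\le 6J.
\end{equation}
The \emph{layered code} outputs $(x[\cdot,\tau],Y[\cdot,\tau])$ at time $\tau$. We write $Y(x)$ to show the message. Note that
\begin{equation}\label{eq:delay}
c[\ell,j,\tau]\text{ depends only on entries $x[\ell,i]$ with }2^j<\tau-i<3\cdot2^j.
\end{equation}

The encoder builds and evaluates the circuit for $P_{2^j}(x[\ell,I])$ during the $2^j$ times between $I$ and $I^+$. It runs $J^2$ such jobs side by side, each at constant speed. So it takes $O(J^2)$ worst-case instructions, and evaluates $O(J^3)$ one-bit XOR gates, per time.

\subsection{Decoding a window}\label{sec:window}

\begin{proposition}\label{prop:layered}
There is $\gamma_1>0$, independent of $J$, such that the following holds. Let $x$ vanish at times up to $a$, and let $L\le2^J$. Given the layered encoding of $x$ on $(a,a+L]$, corrupted at no more than $\gamma_1L$ times, one can find $x$ on $(a,a+\lceil L/2\rceil]$ in time $O(J^2L)$.
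\end{proposition}

Write $\tilde x,\tilde Y$ for the received arrays, and $E\subseteq(a,a+L]$ for the set of corrupted times. In this subsection all messages, and $\tilde x$, are zero at times up to $a$. We speak only of entries and checks at later times.

Fix a \emph{target} $t\in[a,a+L]$. The \emph{lag} of a time $i\le t$ is $t-i+1$, and its \emph{height} is $h(i)=\lfloor\lg(t-i+1)\rfloor$. Entries and checks at times up to $t$ have \emph{ranks}
\[
\operatorname{rank}_t(\text{entry }(\ell,i))=3\ell-h(i),\qquad
\operatorname{rank}_t(\text{check }(r,\tau))=\tfrac12(r-h(\tau)).
\]
Ranks of entries lie in $[3-J,3J]$. Moving the target back can only increase ranks.

\begin{lemma}\label{lem:ranks}
A check depends only on entries of larger lag and no larger rank. Moreover, let $(\ell,i)$ be an entry of rank $m$ and height $h\ge2$. Put $j=h-2$ and $r=6\ell-j$, and let $I$ be the $j$-block containing $i$. Then:
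\begin{enumerate}
\item[(a)] $I\cup I^+\subseteq(t-9\cdot2^j,t]$;
\item[(b)] the entries of layer $\ell$ on $I$, and the checks of row $r$ on $I^+$, have rank at most $m+2$;
\item[(c)] on $I^+$, the terms of row $r$ other than $c[\ell,j,\cdot]$ depend only on entries of rank at most $m-1$ and lag greater than $2^j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that check $(r',\tau)$ depends on entry $(\ell',i')$ through scale $j'$. By \eqref{eq:delay}, $i'<\tau$ and $h(i')\ge\max(j',h(\tau))$. So the entry has rank at most
\begin{equation}\label{eq:rank}
3\ell'-\max(j',h(\tau))=\tfrac12(r'+j')-\max(j',h(\tau))\le\tfrac12(r'-h(\tau)).
\end{equation}
This is the first claim.

The lag of $i$ lies in $[4\cdot2^j,8\cdot2^j)$. So lags on $I$ lie strictly between $3\cdot2^j$ and $9\cdot2^j$, and lags on $I^+$ exceed $2^j$. This gives (a). It also shows that all heights on $I\cup I^+$ are at least $j$, which gives (b), since $3\ell-j=m+2$. Any other term of row $r$ has $(\ell',j')=(\ell+\kappa,j+6\kappa)$ for an integer $\kappa\ne0$. For $\tau\in I^+$ the left side of \eqref{eq:rank} is then at most
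\[
3\ell+3\kappa-\max(j+6\kappa,j)=m+2-3|\kappa|\le m-1.
\]
The entries involved precede $\tau$, so their lags exceed $2^j$. This gives (c).
\end{proof}

Put $\beta=\eps/18$. The next lemma lets the decoder verify partial work.

\begin{lemma}\label{lem:unique}
Let $Z$ be $2\beta$-sparse at $t$. Suppose that at times outside $Z$, the encodings of two messages agree on all entries and checks of $\operatorname{rank}_t$ at most $m+2$. Then the messages agree on all entries of $\operatorname{rank}_t$ at most $m$.
\end{lemma}
\begin{proof}
Let $e$ be the difference of the messages. We show by induction on the rank that $e[\ell,i]=0$ for every entry of rank at most $m$. If $h(i)\le1$, then $i$ is one of the last three times, and $i\notin Z$ because $6\beta<1$. Otherwise take $j,r,I$ from Lemma~\ref{lem:ranks}. By (c) and the induction hypothesis, $Y(e)[r,I^+]=P_{2^j}(e[\ell,I])$. By (b), this word and $e[\ell,I]$ vanish outside $Z$. By (a), each has at most $18\beta2^j=\eps2^j$ nonzero symbols. Now \eqref{eq:dist} gives $e[\ell,I]=0$.
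\end{proof}

The decoder keeps an estimate $z$ of the message. To \emph{refresh} an entry $(\ell,i)$ of height at most $1$, it copies $\tilde x[\ell,i]$ into $z[\ell,i]$. For a larger height it takes $j,r,I$ from Lemma~\ref{lem:ranks} and runs the block decoder on
\[
\tilde x[\ell,I]\qquad\text{and}\qquad \tilde Y[r,I^+]-Y(z)[r,I^+]+P_{2^j}(z[\ell,I]).
\]
The second word is the received row with the other terms, as predicted by $z$, removed. The decoder copies the decoded symbol for time $i$ into $z[\ell,i]$.

For the analysis, let $D(t)$ be the largest integer $d\ge0$ with $|E\cap(t-d,t]|\ge\beta d$. Thus $D(t)\le|E|/\beta$. Say that $z$ is \emph{$(m,\lambda)$-correct} if it equals $x$ on all entries of rank at most $m$ and lag greater than $\lambda$.

\begin{lemma}\label{lem:refresh}
Let $\lambda\ge D(t)$ be an integer. If $z$ is $(m-1,\lambda)$-correct, then after all entries of rank $m$ are refreshed it is $(m,8\lambda)$-correct.
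\end{lemma}
\begin{proof}
Entries of lower rank do not change. Take an entry of rank $m$ and lag greater than $8\lambda$. If its height is at most $1$, then $\lambda=D(t)=0$, so the last three times are uncorrupted. Otherwise its lag is below $8\cdot2^j$, so $2^j>\lambda$. By Lemma~\ref{lem:ranks}(c), the other terms of the row are predicted correctly. Since $9\cdot2^j>D(t)$, part (a) shows that $I\cup I^+$ contains fewer than $9\beta2^j\le\eps2^j$ corrupted times. So the block decoder succeeds.
\end{proof}

Applied alone, this lemma would let the unreliable region grow by a factor of $8$ with every rank. Verification and retreat prevent this growth.

\begin{proof}[Proof of Proposition~\ref{prop:layered}]
Start with $z=0$, target $t=a+L$, and an empty set $A$ of \emph{marks}. For $m=-J,\dots,3J$, perform the following \emph{stage}.
\begin{enumerate}
\item Refresh the entries of ranks $m-1$, $m$, $m+1$ and $m+2$, in this order.
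\item Add to $A$ every time in $(a,t]$ at which the encoding of $z$ differs from the received word in an entry or check of rank at most $m+2$.
\item Replace $t$ by the last time in $[a,t]$ at which $A$ is $\beta$-sparse.
\end{enumerate}
At the end, output $z$ on $(a,a+\lceil L/2\rceil]$.

\emph{What a stage certifies.} Let $t$ be the target after stage $m$. Let $t'$ be the last time in $[a,t]$ at which $A\cup E$ is $2\beta$-sparse. By Lemma~\ref{lem:sun}, $(t',t]$ contains at least $2\beta(t-t')$ elements of $A\cup E$. At most $\beta(t-t')$ of them are in $A$, so $t-t'\le D(t)$.

Ranks only increase when the target moves back, so step~2 compared every entry and check of $\operatorname{rank}_{t'}$ at most $m+2$. At times outside $A\cup E$, the encodings of $z$ and $x$ both agree with the received word on these. Lemma~\ref{lem:unique} therefore gives
\begin{equation}\label{eq:cert}
z=x\text{ on all entries of $\operatorname{rank}_{t'}$ at most $m$, where }t-D(t)\le t'\le t.
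\end{equation}
If a time has lag greater than $2D(t)$ from $t$, then its lag from $t'$ is more than half as large, so its height drops by at most one. Hence $z$ is $(m-1,2D(t))$-correct for the target $t$.

\emph{There are few marks.} Consider stage $m$, and now let $t$ be its initial target. By the previous paragraph, $z$ starts out $(m-2,2D(t))$-correct. For the first stage this holds vacuously. By four applications of Lemma~\ref{lem:refresh}, after step~1 it is $(m+2,\Lambda D(t))$-correct, where $\Lambda=2\cdot8^4$. By the first claim of Lemma~\ref{lem:ranks}, $Y(z)$ and $Y(x)$ agree on checks of rank at most $m+2$ and lag greater than $\Lambda D(t)$. So every new mark lies in $E$ or in $(t-\Lambda D(t),t]$.

At least a $\beta/\Lambda$ fraction of each such interval belongs to $E$. A minimal subfamily of these intervals with the same union covers no point more than twice. Hence, at the end,
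\[
|A|\le(1+2\Lambda/\beta)|E|.
\]

\emph{The target moves little.} By Lemma~\ref{lem:sun}, a retreat of length $d$ passes over at least $\beta d$ marks. Different retreats pass over disjoint intervals, so their total length is at most $|A|/\beta$. After the last stage, \eqref{eq:cert} says that $z=x$ at all times up to $t'$, and
\[
a+L-t'\le|A|/\beta+|E|/\beta\le4\Lambda|E|/\beta^2.
\]
With $\gamma_1=\beta^2/(8\Lambda)$ this is at most $L/2$, so the output is correct.

\emph{Running time.} We maintain $Y(z)$ on the whole window. The entries of a given rank and height $h$ lie in one layer and in an interval of length at most $2^h$. Refreshing them takes at most five block decodings, at cost $O(J2^h)$. We then update $Y(z)$ by encoding the change in $z$. At scale $j$ the change meets blocks of total length at most $2^h+2^{j+1}$, and by \eqref{eq:delay} only scales with $2^j<L$ affect the window. So the update costs $O(J2^h+L)$. Summing over $h\le\lg L\le J$, one rank costs $O(JL)$. Step~2 compares $O(JL)$ words, and step~3 takes time $O(L)$. There are $4J+1$ stages. These bounds hold for every received word.
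\end{proof}

\subsection{Reducing the alphabet}

We return to messages over $\bits^k$. A \emph{track} is a linear online map whose output is sent alongside the message symbols. A track \emph{handles} a length $L$ if the message and the track together have a $(\gamma_2,1/4)$-window decoder for all windows of length $L$. Here $\gamma_2>0$ is a small constant. Neither it nor the constants in the running times depend on the parameters $J$ and $m$ below.

\begin{lemma}\label{lem:long}
For every $J$ there is a track $Q_J$ with $8$ bits per step that handles all $L\in[10J^2,2^J]$. If $J$ bits fit in a word, it is encoded with $O(1)$ instructions and $O(J)$ XOR gates per step.
\end{lemma}
\begin{proof}
Put $B=J^2$ and divide time into \emph{frames} of $B$ steps. The $kB$ message bits of frame $i$ form the entries $x[\cdot,i]$ of the layered code. Pad $Y[\cdot,i]$ to $B$ symbols of $7$ bits. Pairing these with the message symbols of frame $i$ gives $u_i\in(\bits^{k+7})^B$. During frame $i+1$ we compute $Y[\cdot,i]$ and $P_B(u_i)$, using $O(B)$ instructions and $O(JB)$ gates. During frame $i+2$ we send them, at $8$ bits per step.

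Given a window $(a,a+L]$, put $a'=\lfloor a/B\rfloor$ and $L'=\lfloor(a+L)/B\rfloor-a'-2$. Then $L/B-3\le L'\le L/B$. For $i\in(a',a'+L']$, every symbol of $u_i$ and of $P_B(u_i)$ is made of bits that are sent inside the window or known to be zero. Decode these $u_i$. We can fail on $u_i$ only if frame $i$ or frame $i+2$ has more than $\eps B$ errors. This happens for at most $2\gamma_2L/(\eps B)\le\gamma_1L'$ indices $i$, provided $\gamma_2\le\eps\gamma_1/4$. Proposition~\ref{prop:layered} then recovers the message up to time
\[
(a'+L'/2)B\ge a+L/2-5B/2\ge a+L/4,
\]
in time $O(J^2L')=O(L)$.
\end{proof}

The shortest windows use a convolutional code found by exhaustive search, as in~\cite{Sch96,DO26}.

\begin{lemma}\label{lem:short}
For every $m$ there is a track $S_m$ with one bit per step that handles all $L\le m$. It uses tables that can be built in time $2^{O(m)}$. Given the tables, it is encoded with $O(1)$ instructions per step. It is also computed by $O(m)$ XOR gates per step.
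\end{lemma}
\begin{proof}
For $g_0,\dots,g_{m-1}\in\bits^k$, send $s_t=\sum_{i<m}\langle g_i,x_{t-i}\rangle$, where $x$ is zero at times below $1$. Fix $\eta\le1/5$ so small that, for all $L$, at most $2^{L/2}$ words in $(\bits^{k+1})^L$ have at most $\eta L$ nonzero symbols. We want $(x,s)$ to have more than $\eta L$ nonzero symbols on $[1,L]$ whenever $x_1\ne0$ and $L\le m$.

This is automatic for $L<1/\eta$. For random $g_i$ and fixed $x$ with $x_1\ne0$, the word $s_{[1,L]}$ is uniform. So the failure probability is at most $\sum_{L\ge5}2^{-L/2}<1$. Take the lexicographically first good choice.

The code is shift-invariant, so it suffices to decode windows with $a=0$. If $\gamma_2\le\eta/4$, a nearest codeword is within distance $\eta L/2$ of the true one. The two messages then agree on $[1,\lceil L/2\rceil]$. Tabulate nearest codewords for all $L\le m$, and tabulate $s_t$ as a function of the last $m$ inputs.
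\end{proof}

\subsection{Proof of the main construction theorem}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For $e\ge0$ put
\[
J_1=e+5,\qquad J_2=\lceil\lg(10J_1^2)\rceil,\qquad m=10J_2^2.
\]
The track $U_e=(Q_{J_1},Q_{J_2},S_m)$ has $17$ bits per step and handles all $L\le2^{e+5}$. The code $T$ sends the following.
\begin{itemize}
\item The message symbol itself.
\item During $(2^e,2^{e+5}]$, the track $U_e$ applied to $x_{2^e+1},x_{2^e+2},\dots$. At most five values of $e$ are active at once, so $85$ bits suffice.
\item During $(2\cdot2^e,3\cdot2^e]$, the word $P_{2^e}(x_{[1,2^e]})$. These intervals are disjoint, so one bit suffices.
\end{itemize}
Unused bits are zero.

The tables for $U_e$ take time $2^{O(\log^2(e+5))}=O(2^e)$, and are built during the steps in $(2^{e-1},2^e]$. The word $P_{2^e}(x_{[1,2^e]})$ is computed during $(2^e,2^{e+1}]$. At time $t$, every active $e$ has $J_1,J_2,m=O(\log(t+1))$. So $T$ has a real-time encoder, and an online XOR circuit with $O(\log(t+1))$ gates of fan-in two at time $t$.

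Now consider a window $(a,a+L]$ with at most $\gamma L$ errors, where $\gamma\le\min(\gamma_2,\eps/6)$ is a positive rational. If $L\le2$, there are no errors and we read off the message. If $L\le15a$, put $e=\lfloor\lg a\rfloor$. The window lies in $(2^e,2^{e+5}]$ and the tables for $U_e$ are ready by step $a$, so $U_e$ recovers $\lceil L/4\rceil$ symbols.

Otherwise $L>15a$ and $L\ge3$. Take the largest $e$ with $3\cdot2^e\le a+L$. Then $2^e>(a+L)/6>a+L/9$. The word $P_{2^e}(x_{[1,2^e]})$ is sent inside the window, and there are at most $\gamma L\le\eps2^e$ errors. Since $x$ is known on $[1,a]$, Lemma~\ref{lem:block} recovers $x_{[1,2^e]}$ in time $O(L)$.

Thus $T$ has a $(\gamma,1/9)$-window decoder, and Proposition~\ref{prop:realtime} completes the proof.
\end{proof}

\section{Lower bounds for arbitrary tree codes}\label{sec:lower}

We use the notation of Theorem~\ref{thm:lower}.

\subsection{Information transfer}

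Let $n'=K^H\lfloor n/K^H\rfloor\ge n/2$. For each $j\in[0,H]$, partition $[1,n']$ into consecutive intervals of length $K^j$. For $j<H$, call such an interval $I$ a \emph{sender} if it lies in the first half of its parent, the interval of length $K^{j+1}$ containing it. Let $R(I)$ be the part of the parent after $I$.

There are at most $n$ senders, and
\begin{equation}\label{eq:total}
\sum_I|I|=Hn'/2\ge Hn/4.
\end{equation}
Each time lies in $R(I)$ for at most $KH$ senders $I$. Each pair of times lies in $I\times R(I)$ for \emph{at most one} sender, since the parent of $I$ must be the smallest interval of the partitions that contains both.

\begin{lemma}\label{lem:transfer}
If $x$ and $x'$ agree before a sender $I$ and differ on $I$, then $T(x)$ and $T(x')$ differ on $R(I)$.
\end{lemma}
\begin{proof}
We have $|R(I)|\ge K|I|/2\ge|I|/\delta$. So the encodings differ in at least $\delta(|R(I)|+1)>|I|$ positions of $I\cup R(I)$.
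\end{proof}

\begin{lemma}\label{lem:coding}
Suppose that a uniformly random $b$-bit string can be recovered from a set of $N$ integers in $[1,Q]$, each carrying a $w$-bit label. Here $N$ and $Q$ may depend on the string, and are not given to the recovery procedure separately. Then for every $G\ge1$,
\[
b\le1+(w+2+2\lg G)\,\Ex[N]+2\,\Ex[Q]/G.
\]
\end{lemma}
\begin{proof}
List the integers in increasing order. For each, write a $1$, then its gap $g$ from the previous integer (or from $0$) in Elias's prefix-free code, and then its label. End with a $0$. A gap takes at most $1+2\lg g\le1+2\lg G+2g/G$ bits, and the gaps sum to at most $Q$. The description is prefix-free, so its expected length is at least $b$.
\end{proof}

\subsection{Proof of the lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
\emph{Circuits.} Fix all inputs outside a sender $I$. The gates with times before $I$ are then constant. So the values on the wires from times in $I$ to times in $R(I)$ determine $T(x)_{R(I)}$. By Lemma~\ref{lem:transfer} they determine $x_I$, so there are at least $k|I|$ such wires. No wire is counted for two senders, and \eqref{eq:total} gives the bound.

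\emph{Cell probes.} Let $Q_I$ be the number of probes made during $R(I)$. Let $N_I$ be the number of these that read a cell last written during $I$. Fix the inputs outside $I$. Suppose we are told which probes of $R(I)$ are of this kind, and what they return. Every other read returns a value present just before $I$, or a value written during $R(I)$. So we can simulate the encoder on $R(I)$, and find $x_I$ by Lemma~\ref{lem:transfer}.

Apply Lemma~\ref{lem:coding} with $G=KH$, and average over the fixed inputs:
\[
k|I|\le1+(w+2+2\lg(KH))\,\Ex[N_I]+2\,\Ex[Q_I]/(KH).
\]
Let $\mathcal P$ be the expected total number of probes. Then $\sum_I\Ex[N_I]\le\mathcal P$ and $\sum_I\Ex[Q_I]\le KH\mathcal P$. Summing over $I$ gives $kHn/4\le n+(w+4+2\lg(KH))\mathcal P$.

\emph{Locality.} Since the distance is positive, a prefix of a codeword determines the corresponding message prefix. It also has exactly $2^k$ one-symbol continuations, if its length is below $n$.

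Fix $x$ and $\tau$. For each symbol that cannot follow $T(x)_{[1,\tau)}$, choose a witness for the word obtained by appending it. Let $W_\tau(x)$ be the union of these witnesses, so that $|W_\tau(x)|\le q|\Sigma|$. For a sender $I$ put
\[
V_I(x)=I\cap\bigcup_{\tau\in R(I)}W_\tau(x).
\]
Each pair of times serves at most one sender, so $\sum_I|V_I(x)|\le nq|\Sigma|$.

Suppose that $x'$ agrees with $x$ before $I$, and that $T(x')$ agrees with $T(x)$ on $V_I(x)$. We claim that $x'_I=x_I$. Let $y$ equal $T(x')$ up to the end of $I$, and $T(x)$ on $R(I)$. We show by induction on $\tau\in R(I)$ that $y_{[1,\tau]}$ is a prefix of a codeword.

The word $y_{[1,\tau)}$ is such a prefix, and it agrees with $T(x)$ on $W_\tau(x)\cap[1,\tau)$. So any symbol that cannot follow $T(x)_{[1,\tau)}$ cannot follow $y_{[1,\tau)}$ either. Both prefixes have exactly $2^k$ continuations, so they have the same ones. In particular $y_\tau=T(x)_\tau$ can follow $y_{[1,\tau)}$.

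Thus $y$ encodes a message that agrees with $x'$ up to the end of $I$, and $y$ agrees with $T(x)$ on $R(I)$. Lemma~\ref{lem:transfer} proves the claim.

So, once the inputs outside $I$ are fixed, $x_I$ can be recovered from the set $V_I(x)$ labeled by the symbols of $T(x)$. Lemma~\ref{lem:coding} with $Q=|I|$ and $G=4$ gives
\[
k|I|\le1+(\lceil\lg|\Sigma|\rceil+6)\,\Ex|V_I(x)|+|I|/2.
\]
Summing over $I$ gives $kHn/8\le n+nq|\Sigma|(\lceil\lg|\Sigma|\rceil+6)$.
\end{proof}

\section{Applications of real-time decoding}\label{sec:apps}

\subsection{Interactive coding}

Consider a protocol in which two parties exchange one bit each in every round. Running Schulman's simulation~\cite{Sch96} with our code gives the following.

\begin{corollary}
There is $\delta>0$ such that every $n$-round protocol can be simulated deterministically in $2n$ rounds over a constant alphabet, despite $\delta n/4$ adversarial symbol errors. In each round, each party executes $O(1)$ instructions and evaluates its next-bit function once.
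\end{corollary}
\begin{proof}
Extend the protocol by zeros past round $n$. Each party holds a partial transcript, which is a sequence of pairs of bits. In each round it sends its previous move, together with its protocol bit for its current transcript, through the code of Theorem~\ref{thm:upper} with $k=4$. A move appends a pair, deletes a pair, or stays. The move sent in the first round is ``stay'', and illegal decoded moves are read as ``stay''.

The decoder's stack yields an estimate of the other party's transcript and bit. If the two transcripts appear equal, the party appends the pair formed by the two bits. If its own appears to be a proper prefix of the other, it stays. Otherwise it deletes. The stack changes by $O(1)$ pushes and pops per round. By logging deleted pairs, a party can therefore maintain the estimated transcript, and the length of its common prefix with its own, in constant time.

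Let $g$ be the length of the common prefix of the two actual transcripts. This prefix is correct, since each party's own bits are correct in its transcript. Let $g'$ be the length of the longer transcript. The potential $2g-g'$ rises by one when both decoders are right, and otherwise falls by at most three. By Lemma~\ref{lem:sun}, a decoder is wrong in at most $n/4$ rounds. So at the end $g\ge2g-g'\ge2n-4(n/4)=n$.
\end{proof}

\subsection{Anytime reliability}

Control over a noisy channel calls for an error probability that decays exponentially with the delay~\cite{SM06}. Our code achieves this with bounded computation in every step.

\begin{corollary}
Suppose that each symbol of the code of Theorem~\ref{thm:upper} is corrupted independently with a fixed probability less than $\delta$. Then there is $\alpha>0$ such that, for all $t\ge d$, the stack after step $t$ begins with $x_{[1,t-d]}$ except with probability $O(2^{-\alpha d})$.
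\end{corollary}
\begin{proof}
Let $t-u$ be the last time up to $t$ at which the errors are $\delta$-sparse. The stack was correct at that time, and has been popped at most $Cu$ times since. So a failure requires $(C+1)u>d$. By Lemma~\ref{lem:sun}, $(t-u,t]$ contains at least $\delta u$ errors. Apply the Chernoff bound and sum over $u>d/(C+1)$.
\end{proof}

\end{document}
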